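\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Dict}{\mathcal{D}}
\newcommand{\Inct}{\mathbf{D}^\top}
\newcommand{\xs}{\beta^\star}
\newcommand{\xe}{\hat\beta}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sep}{sep}

\title{A near-minimax oracle inequality\\ for every graph and every symmetric class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A signal on the $n$ vertices of a graph is observed in Gaussian noise. The usual models for it (few discontinuities, bounded total variation, Sobolev, Lipschitz, Mumford--Shah) constrain only the sorted amplitudes of its differences along the edges. We show that, on every graph, a single estimator is minimax up to a factor $\log^6 n$ over all classes of this kind simultaneously. We also identify the minimax risk of each class, up to the same factor, as the energy of the largest hypercube of disjointly supported bumps that it contains. No compatibility factor or other geometric assumption is involved. The estimator is a multiscale nonlinear filter, which runs in polynomial time after a preprocessing of the graph. We give a polynomial-time preprocessing that suffices for all convex symmetric classes and all concave edge costs, hence for the $\ell_q$ balls with $0\le q\le\infty$.
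\end{abstract}

\tableofcontents

\section{Introduction}

A signal on a graph is considered regular when its differences along the edges are small in some sense. Most of them may vanish, as in a segmented image. All of them may be moderate, as in a smooth field. A few large jumps may also coexist with a smooth background, as in the Mumford--Shah model \cite{CCS}. In practice one rarely knows which description applies.

For sequences, and for functions on an interval, one does not need to know. Wavelet thresholding is nearly minimax over a whole scale of smoothness classes \cite{DJKP}. Thresholding at a data-driven level adapts to unknown sparsity \cite{ABDJ}, and so does Slope \cite{Bogdan,SuCandes}. Sparse projections are nearly minimax over any given ball of a symmetric norm \cite{Neykov}. These results rely on an orthonormal basis in which the constraints are symmetric. The edge differences of a graph signal are not coordinates in such a basis, and they are tied to each other along every cycle.

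Accordingly, the theory on graphs has proceeded one class and one geometry at a time. The Total Variation (TV) denoiser \cite{ROF,WSST} is nearly optimal for signals with few discontinuities on grids of dimension at least two \cite{HR}. Bellec, Salmon and Vaiter \cite{BSV} introduced Graph-Slope, which penalizes the sorted edge differences, and proved a sharp oracle inequality that adapts to the number $s$ of discontinuities. Both bounds involve a compatibility factor and a norm of the pseudo-inverse of the incidence matrix, and can be far from optimal. On the path, the TV denoiser itself has worst-case risk at least $\sigma^2\sqrt{sn}$, up to logarithms, for any fixed tuning parameter \cite{FG}.

Fan and Guan \cite{FG} obtained the rate $\sigma^2 s\log n$ on every graph by approximate $\ell_0$ penalization. This is nearly minimax when the average degree is bounded. For signals of bounded variation, the fused Lasso along a depth-first search attains on every graph the rate of the path, which is optimal for trees of bounded degree \cite{DFS} but not for grids \cite{HR}. Linear smoothers suit Sobolev classes, whose rates are known under conditions on the Laplacian spectrum \cite{KvZ}, but they lose polynomial factors on TV balls \cite{SWT}. Several wavelet constructions are available on graphs, for instance \cite{HVG,SKS}. To our knowledge, no method was known to be nearly minimax for both smooth and discontinuous signals on an arbitrary graph.

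We prove that such a method exists, and that it covers \emph{every} class defined through the sorted amplitudes of the edge differences (Theorem~\ref{thm:main}). The proof identifies the minimax risk of each class up to logarithms (Corollary~\ref{cor:minimax}). For classes given by a symmetric convex set or by a concave edge cost, the whole procedure takes polynomial time (Theorem~\ref{thm:poly}).

The argument can be summarized as follows. To estimate the signal at a vertex with accuracy about $\sigma/\sqrt v$, one needs $v$ other vertices that carry nearly the same value. Choosing these partners is a zero-sum game against the signal. If the statistician has a good strategy at each scale, a clipped filter turns these strategies into an estimator. If the opponent has a good strategy, a few samples from it define a metric on the graph in which many vertices have small balls. These balls carry disjoint bumps that belong to the class, so that no estimator can do well.

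Several ingredients come from earlier work. Reducing a minimax problem to a hardest hyperrectangle goes back to \cite{DLM}. For the Sobolev class, the role of disjointly supported functions is already apparent in the higher-order Cheeger inequalities of \cite{LOT}. We build the bumps by region growing \cite{LR}. The filter is a relative of adaptive weights smoothing \cite{PS}, and its analysis matches a smoothing scale to each amplitude as in \cite{Ledoux}. The duplication of the sample is a standard device in aggregation \cite{Nemirovski}. The preprocessing uses multiplicative weights \cite{AHK}, in the spirit of oblivious routing \cite{Racke,GHZ}.

\subsection{Model and notation}

Let $\G=(V,E)$ be a connected simple graph with $n\ge2$ vertices and $p$ edges, and let $\Inct\in\R^{p\times n}$ be its incidence matrix. Thus $|\Inct\beta|_e=|\beta(x)-\beta(x')|$ for an edge $e=\{x,x'\}$. We observe
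\[
y=\xs+\varepsilon,\qquad \varepsilon\sim\mathcal N(0,\sigma^2\mathrm{Id}_n),
\]
with $\sigma$ known. The norm $\norm{\cdot}$ is Euclidean, and losses are not divided by $n$. The letter $C$ denotes numerical constants that may change from line to line. We set
\[
L=\lceil\log_2 n\rceil+1,\qquad \ell=\lceil\log_2p\rceil\le 2L-1,\qquad k_i=\min(2^i,p)\quad(0\le i\le\ell).
\]
For $\alpha\in\R^p$, we write $|\alpha|_1^\downarrow\ge\dots\ge|\alpha|_p^\downarrow$ for its sorted amplitudes and $\norm{\alpha}_{(k)}$ for the sum of the $k$ largest.

\paragraph{Symmetric classes.} For $\beta\in\R^n$, let
\[
\Theta(\beta)=\big\{\beta'\in\R^n:\ |\Inct\beta'|^\downarrow_k\le|\Inct\beta|^\downarrow_k\ \text{ for all }k\in[p]\big\}.
\]
A nonempty set $\Theta\subset\R^n$ is a \emph{symmetric class} if $\Theta(\beta)\subset\Theta$ for every $\beta\in\Theta$. Two families of examples will be used.
\begin{itemize}
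\item A \emph{cost} is a nondecreasing function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$. It defines $\Theta_\varphi=\{\beta:\sum_e\varphi(|\Inct\beta|_e)\le1\}$.
\item A \emph{symmetric convex set} is a nonempty convex $K\subset\R^p$ that is invariant under permutations and sign changes of the coordinates. It defines $\Theta_K=\{\beta:\Inct\beta\in K\}$.
\end{itemize}
These include the signals with at most $s$ discontinuities, the TV, Sobolev and Lipschitz balls, and the balls of the Graph-Slope penalty.

\paragraph{Minimax risk and bump energy.} Let $R(\Theta)=\inf_{\tilde\beta}\sup_{\xs\in\Theta}\EE\norm{\tilde\beta-\xs}^2$. The \emph{bump energy} of $\Theta$ is
\[
H(\Theta)=\sup\ \sum_{i=1}^M\norm{g_i}^2 ,
\]
where the supremum is over all $M$ and all $g_1,\dots,g_M\in\R^n$ with disjoint supports such that $\norm{g_i}\le\sigma$ for each $i$, and $\sum_i\pm g_i\in\Theta$ for all choices of signs. It increases with $\Theta$. For a symmetric class,
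\begin{equation}\label{eq:basic}
H(\Theta)\ge\sigma^2,\qquad H(t\Theta)\le t^2H(\Theta)\quad(t\ge1),\qquad R(\Theta)\ge H(\Theta)/7 .
\end{equation}
The first bound comes from the constant bump $\sigma/\sqrt n$, and the second from dividing the bumps by $t$. For the third, draw the signs independently and uniformly. Any estimator gets the sign of $g_i$ wrong with probability at least $\mathbb P(\mathcal N(0,1)>1)>1/7$, and then its squared error in the direction of $g_i$ is at least $\norm{g_i}^2$.

For example, take the path and the class $\norm{\Inct\beta}_1\le B$. Indicators of $k$ intervals of length about $n/k$, with height $\sigma\sqrt{k/n}$, are admissible when $\sigma k^{3/2}n^{-1/2}$ is below a constant times $B$. This gives the familiar rate $\sigma^{4/3}B^{2/3}n^{1/3}$.

\subsection{The Graph-Cascade estimator}

Let $J=\lfloor\log_{64}n\rfloor$. For $0\le j\le J$, define a volume and four amplitudes by
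\[
v_j=64^j,\qquad \eta_j=\sigma/\sqrt{v_j},\qquad r_j=2L\eta_j,\qquad u_j=8r_j,\qquad U_j=8u_j .
\]
Let $\mathcal P_j$ be the set of $n\times n$ matrices with entries in $[0,1/v_j]$ and rows summing to one. Row $x$ of such a matrix describes the partners of the vertex $x$. A \emph{chain} is a sequence $(P_1,\dots,P_J)$ with $P_j\in\mathcal P_j$, and a \emph{dictionary} $\Dict$ is a finite set of chains.

To avoid relying too much on any one vertex, we first balance each $P_j$. With $m_j(x')=\sum_xP_j(x,x')$, let
\begin{equation}\label{eq:Q}
Q_j(x,x'')=P_j(x,x'')\,\one\{m_j(x'')\le1\}+\sum_{x':\,m_j(x')>1}\frac{P_j(x,x')P_j(x'',x')}{m_j(x')} .
\end{equation}
Draw $\xi\sim\mathcal N(0,\sigma^2\mathrm{Id}_n)$ independently of $y$ and put $y^\pm=y\pm\xi$. These are two independent observations of $\xs$ with noise variance $2\sigma^2$. Write $\clip_t$ for the projection onto $[-t,t]$. Each chain defines a filter, which starts from $b_0=y^+$ and computes for $j=1,\dots,J$
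\begin{equation}\label{eq:filter}
\begin{aligned}
g_j(x)&=\sum_{x'}Q_j(x,x')\Big[y^+(x')-b_{j-1}(x')+\clip_{3U_{j-1}}\big(b_{j-1}(x')-b_{j-1}(x)\big)\Big],\\
b_j(x)&=b_{j-1}(x)+\clip_{U_{j-1}}\big(g_j(x)\big).
\end{aligned}
\end{equation}
Without clipping, $b_j$ would be the local average $Q_jy^+$. The inner clipping limits the influence of partners that lie across a jump. The outer one limits the damage at vertices whose partners were badly chosen.

The candidates are $y^+$ and the outputs $b_J$ of the chains in $\Dict$. The \emph{Graph-Cascade} estimator $\xe=\xe_\Dict$ is a candidate closest to $y^-$. Given $\Dict$, it is computed in $O(|\Dict|\,Ln^3)$ operations.

Two quantities drive the analysis. The first measures how often a signal separates vertices from their partners:
\[
\sep(P,\beta,t)=\sum_{x,x'}P(x,x')\,\one\{|\beta(x)-\beta(x')|>t\},\qquad S_j(P,\beta)=\sep(P,\beta,u_j).
\]
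The second counts isolated vertices. For edge lengths $w\in[0,\infty)^E$, let $d_w$ be the shortest-path distance, $B_w(x,r)$ the closed ball, and
\[
N_j(w,r)=\big|\{x\in V:\ |B_w(x,r)|<v_j\}\big| .
\]

\section{Theoretical guarantees: a universal oracle inequality}

Our main result holds without any assumption on the graph or on the signal.

\begin{thm}\label{thm:main}
For every connected graph $\G$ there is a dictionary $\Dict$ of at most $n^C$ chains, depending only on $\G$, such that for all $\sigma>0$ and all $\xs\in\R^n$,
\begin{equation}\label{eq:oracle}
\EE\norm{\xe_\Dict-\xs}^2\le C\inf_{\beta\in\R^n}\Big[\norm{\beta-\xs}^2+L^6\,H\big(\Theta(\beta)\big)\Big].
\end{equation}
\end{thm}

\begin{proof}
By scaling we may take $\sigma=1$.

\emph{The dictionary.} For $\beta\in\R^n$ and $0\le i\le\ell$, let $a_i(\beta)=|\Inct\beta|^\downarrow_{k_i}$, and let $\bar a_i(\beta)$ be its projection onto $[n^{-2},U_0]$. The \emph{type} of $\beta$ is the sequence $(\lceil\log_2\bar a_i(\beta)\rceil)_{0\le i\le\ell}$. It is nonincreasing, has length at most $2L$, and takes its values among $O(L)$ integers. Hence there are at most $2^{O(L)}\le n^C$ types. For each type $\tau$ and each $j\in[J]$, let $P_j^\tau$ attain
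\[
\mathcal V_j(\tau)=\min_{P\in\mathcal P_j}\ \max_{\beta'\text{ of type }\tau}S_j(P,\beta') .
\]
The maximum involves finitely many distinct linear functions of $P$. Let $\Dict$ consist of the chains $(P_1^\tau,\dots,P_J^\tau)$.

Fix $\beta$, let $\tau$ be its type, and write $H=H(\Theta(\beta))\ge1$. Since $J\le L$, by Lemma~\ref{lem:risk} it is enough to prove that
\begin{equation}\label{eq:goal}
\mathcal V_j(\tau)\le CL^3v_jH\qquad\text{for all }j\in[J].
\end{equation}
We fix $j$ and drop it from the notation.

\emph{The opponent's strategy.} By von Neumann's minimax theorem, there is a finitely supported distribution $\mu$ on signals of type $\tau$ such that
\[
\mathcal V(\tau)=\min_{P\in\mathcal P}\sum_{x,x'}P(x,x')\,\pi(x,x'),\qquad \pi(x,x')=\mu\{\beta':|\beta'(x)-\beta'(x')|>u\}.
\]
Let $z_x$ be the $v$-th smallest of the $n$ numbers $\pi(x,x')$, $x'\in V$, and let $I_z=\{x:z_x\ge z\}$. Putting mass $1/v$ on the $v$ smallest entries of each row gives
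\begin{equation}\label{eq:layer}
\mathcal V(\tau)\le\sum_xz_x\le1+\int_{1/n}^1|I_z|\,dz .
\end{equation}

\emph{From samples to a metric.} Fix $z\in[1/n,1]$, let $m=\lceil2L/z\rceil\le3L/z$, and draw $\beta^1,\dots,\beta^m$ independently from $\mu$. We have $n^2(1-z)^m\le n^2e^{-2L}<1$. So we can fix a realization in which every pair with $\pi(x,x')\ge z$ satisfies $|\beta^h(x)-\beta^h(x')|>u$ for some $h$. Define
\[
w_e=\frac12\max_{h\le m}\ \min\big\{(|\Inct\beta^h|_e-2n^{-2})_+,\ u\big\}.
\]
A simple path joining such a pair has fewer than $n$ edges, and the amplitudes $|\Inct\beta^h|_e$ along it sum to more than $u$. Its $w$-length is therefore at least $(u-2/n)/2$. This exceeds $r=u/8$, because $u\ge32/\sqrt n$. If $x\in I_z$, fewer than $v$ vertices $x'$ satisfy $\pi(x,x')<z$, so $|B_w(x,r)|<v$. Thus
\begin{equation}\label{eq:IN}
|I_z|\le N(w,r).
\end{equation}

\emph{The cost of the metric.} Consider the cost
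\[
\varphi(t)=\sum_{i=0}^\ell2^{1-i}\,\one\{t>a_i(\beta)\}.
\]
If $\beta'\in\Theta_\varphi$, at most $2^{i-1}$ edges satisfy $|\Inct\beta'|_e>a_i(\beta)$. For $2^{i-1}<k\le k_i$, this gives $|\Inct\beta'|_k^\downarrow\le a_i(\beta)\le|\Inct\beta|^\downarrow_k$. These ranges of $k$ cover $[p]$, hence $\Theta_\varphi\subset\Theta(\beta)$.

Suppose now that $w_e>a_i(\beta)$. Then $a_i(\beta)<u/2$ and, for some $h$,
\[
|\Inct\beta^h|_e>2a_i(\beta)+2n^{-2}\ge2\bar a_i(\beta)\ge\bar a_i(\beta^h),
\]
where the last step uses that $\beta^h$ and $\beta$ have the same type. Moreover $\bar a_i(\beta^h)\le2\bar a_i(\beta)\le\max(u,2n^{-2})<U_0$, so that $\bar a_i(\beta^h)\ge a_i(\beta^h)$. For each $h$, fewer than $k_i\le2^i$ edges satisfy $|\Inct\beta^h|_e>a_i(\beta^h)$. Hence at most $m2^i$ edges satisfy $w_e>a_i(\beta)$, and
\[
\sum_e\varphi(w_e)\le2m(\ell+1)\le12L^2/z .
\]
Lemma~\ref{lem:bumps} and \eqref{eq:IN} now give $|I_z|\le96L^2vH/z$. Inserting this in \eqref{eq:layer} proves \eqref{eq:goal}.
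\end{proof}

The class $\Theta(\xs)$ is the smallest symmetric class containing $\xs$. The estimator therefore competes with a statistician who is told all the amplitudes of the edge differences, but not their positions. Taking $\beta=\xs$ in \eqref{eq:oracle} and using \eqref{eq:basic} gives the following.

\begin{cor}\label{cor:minimax}
On every connected graph, for every $\sigma>0$ and simultaneously for all symmetric classes $\Theta$,
\[
\frac{H(\Theta)}7\ \le\ R(\Theta)\ \le\ \sup_{\xs\in\Theta}\EE\norm{\xe_\Dict-\xs}^2\ \le\ CL^6H(\Theta)\ \le\ 7CL^6R(\Theta).
\]
\end{cor}

Thus disjoint bumps account for the whole difficulty of first-order denoising on graphs, up to logarithms.

\begin{rem}
At least one logarithm is needed in the comparison of $R$ with $H$. Consider the class $\norm{\Inct\beta}_0\le s$ on the path, and $M\ge2$ nonzero admissible bumps. Each has a boundary edge, and each edge meets at most two supports. With random signs, each boundary edge carries a nonzero difference with probability at least $1/2$. Hence $M\le4s$ and $H\le4s\sigma^2$. On the other hand, $R$ is at least of order $\sigma^2s\log(en/s)$ for $8\le s\le n-1$ \cite{FG}.
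\end{rem}

\begin{rem}
The inequality of \cite{BSV} has leading constant one. No estimator can achieve this with the remainder of \eqref{eq:oracle}. Take the star with $p$ leaves and $\sigma=1$. Let $\xs$ vanish at the center and be i.i.d.\ $\mathcal N(0,t^2)$ on the leaves, with $t=p^{-1/6}$. The Bayes risk is $pt^2/(1+t^2)\ge pt^2-p^{1/3}$. The oracle $\beta=\xs/\norm{\xs}$ satisfies
\[
\EE\norm{\beta-\xs}^2=pt^2-2\EE\norm{\xs}+1\le pt^2-2\sqrt{2/\pi}\,p^{1/3}+1 .
\]
So a sharp inequality needs a remainder of at least $p^{1/3}/2-1$. Yet the sample mean has risk at most $2$ on $\Theta(\beta)$, whence $H(\Theta(\beta))\le14$.
\end{rem}

\section{Computation in polynomial time}

The dictionary of Theorem~\ref{thm:main} is computed once for each graph, but the games that define it have exponential size. We now replace them by shortest-path computations. Running times count arithmetic operations and comparisons.

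\subsection{Algorithm for the dictionary}

In this subsection $\sigma=1$. A \emph{parameter} consists of two nondecreasing sequences $(T_i)_{0\le i\le\ell}$ and $(s_j)_{1\le j\le J}$. The $s_j$ are powers of two in $[1,4p]$. The $T_i$ are either all zero, or all powers of two in $[n^{-3},n^4]$. There are at most $2^{O(L)}\le n^C$ parameters. Each one defines the functions
\[
\psi^0(t)=\min_{0\le i\le\ell}T_i\,(4Lt+2^{-i}),\qquad \psi_j(t)=\psi^0(t)+2s_ju_jt\qquad(t\ge0).
\]
Note that $\psi_j$ is a minimum of affine functions with nonnegative slopes and intercepts. We say that $\beta$ \emph{fits} the parameter at scale $j$ if there is a probability vector $c'$ on $E$ with
\begin{equation}\label{eq:fit}
\min(|\Inct\beta|_e,u_j)\le\psi_j(c'_e)\qquad\text{for all }e\in E .
\end{equation}
Since $\psi_j$ is nondecreasing, it suffices to find such a $c'\ge0$ of total mass at most one.

\paragraph{Algorithm 1.} The input is a parameter and a scale $j$. Start from the weights $\omega_e=1$, and repeat the following round $M=4npL$ times.
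\begin{enumerate}
\item Set $c_e=\frac12\,\omega_e/\sum_f\omega_f+\frac1{2p}$. For each $z\in\{1,2^{-1},\dots,2^{-L}\}$, compute all shortest paths for the lengths $w^z_e=\psi_j(c_e/z)$. Initialize a matrix $P$ and a load vector $\Lambda\in\R^E$ to zero.
\item For each vertex $x$, let $z_x$ be the smallest such $z$ with $|B_{w^z}(x,u_j/2)|\ge v_j$, and choose $v_j$ vertices in this ball. For each chosen $x'$, set $P(x,x')=1/v_j$ and add $2\lambda_e/(u_jv_j)$ to $\Lambda_e$ for each edge $e$ of a shortest path from $x$ to $x'$. Here $\lambda_e$ is the slope of an affine function that attains the minimum defining $\psi_j(c_e/z_x)$.

If no $z$ qualifies, set $z_x=1$, put $P(x,x')=1/v_j$ for $v_j$ arbitrary vertices $x'$, and add $1$ to every $\Lambda_e$.
\item Multiply each $\omega_e$ by $1+\Lambda_e/(2np)$.
\end{enumerate}
The output $P_j\in\mathcal P_j$ is the average of the $M$ matrices $P$.

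\medskip
Let $\Dict_{\rm poly}$ contain the chain $(P_1,\dots,P_J)$ obtained from each parameter. This dictionary is computed from $\G$ alone in time $n^C$, and it is used for all values of $\sigma$. The quality of a chain is governed by
\[
\Gamma_j=\sup_{c,z}\ \frac z{v_j}\,N_j\big((\psi_j(c_e/z))_{e\in E},\,4r_j\big),
\]
where $c$ ranges over the probability vectors on $E$ and $z$ over $(0,1]$.

\begin{lem}\label{lem:algo}
If $\beta$ fits the parameter at scale $j$, then $S_j(P_j,\beta)\le CLv_j(1+\Gamma_j)$.
\end{lem}

\begin{proof}
Drop the index $j$, let $c'$ satisfy \eqref{eq:fit}, and consider one round. Let $\gamma$ be the path selected from $x$ to $x'$. For $e\in\gamma$, the selected affine function $t\mapsto\kappa_e+\lambda_et$ dominates $\psi$, has $\kappa_e\ge0$, and equals $w_e^{z_x}$ at $c_e/z_x$. Since $\gamma$ has length at most $u/2$,
\[
\sum_{e\in\gamma}\kappa_e\le\frac u2,\qquad \frac2u\sum_{e\in\gamma}\lambda_ec_e\le z_x .
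\]
If $|\beta(x)-\beta(x')|>u$, then
\[
u\le\sum_{e\in\gamma}\min(|\Inct\beta|_e,u)\le\frac u2+\sum_{e\in\gamma}\lambda_ec'_e,
\]
so that $(2/u)\sum_{e\in\gamma}\lambda_ec'_e\ge1$. A vertex for which no $z$ qualifies contributes exactly $1$ to both $\langle\Lambda,c\rangle$ and $\langle\Lambda,c'\rangle$. Summing over $x$, we obtain
\begin{equation}\label{eq:round}
S(P,\beta)\le\langle\Lambda,c'\rangle,\qquad\langle\Lambda,c\rangle\le\sum_xz_x .
\end{equation}
The vertices with $z_x=2^{-L}$ contribute at most $1$ to the last sum. Any other vertex is counted by $N(w^z,u/2)$, either for $z=z_x/2$ or for $z=z_x=1$. As $u/2=4r$,
\[
\sum_xz_x\le1+2\sum_zzN(w^z,4r)\le A,\qquad A:=1+2(L+1)v\Gamma .
\]

We also have $\langle\Lambda,c\rangle\le n$ and $c_e\ge1/(2p)$, so $\Lambda_e/(2np)\in[0,1]$. In each round the total weight is multiplied by at most $1+\langle\Lambda,c\rangle/(np)\le\exp(A/(np))$. Let $\bar\Lambda$ be the average load over the $M$ rounds. Since $1+t\ge2^t$ on $[0,1]$, the final weight of any edge $e$ satisfies
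\[
2^{M\bar\Lambda_e/(2np)}\le\omega_e\le p\exp\big(MA/(np)\big).
\]
With $M=4npL$ and $\log_2p\le2L$, this yields $\bar\Lambda_e\le1+3A$. Averaging the first inequality of \eqref{eq:round} over the rounds gives $S(P_j,\beta)\le\langle\bar\Lambda,c'\rangle\le1+3A$.
\end{proof}

\subsection{Guarantees for the polynomial-time estimator}

\begin{thm}\label{thm:poly}
Let $\G$ be a connected graph and let $\xe$ be the Graph-Cascade estimator with dictionary $\Dict_{\rm poly}$. Including the construction of the dictionary, $\xe$ is computed in time $n^C$. For all $\sigma>0$ and all $\xs,\beta\in\R^n$, the following bounds hold.
\begin{enumerate}
\item[(i)] If $\beta\in\Theta_\varphi$ for some concave cost $\varphi$, then
\[
\EE\norm{\xe-\xs}^2\le C\big[\norm{\beta-\xs}^2+L^5H(\Theta_\varphi)\big].
\]
\item[(ii)] If $\Inct\beta=\alpha+\theta$, where $\alpha$ belongs to a symmetric convex set $K$ and $\norm{\theta}_0\le s$ for some $s\in\{0,\dots,p\}$, then
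\[
\EE\norm{\xe-\xs}^2\le C\big[\norm{\beta-\xs}^2+L^5H(\Theta_K)+L^4\sigma^2s\big].
\]
\end{enumerate}
The estimator does not use $\varphi$, $K$ or $s$.
\end{thm}

\begin{proof}
Take $\sigma=1$. If $\beta$ fits a parameter at all scales, Lemmas~\ref{lem:risk} and~\ref{lem:algo} give
\begin{equation}\label{eq:viaGamma}
\EE\norm{\xe-\xs}^2\le C\Big[\norm{\beta-\xs}^2+L^4\big(1+\max_j\Gamma_j\big)\Big].
\end{equation}
It remains to choose the parameter and to bound $\Gamma_j$. Fix $c$ and $z$ as in the definition of $\Gamma_j$, and write $\psi_j(c_e/z)=w_e^0+w_e^1$ with $w^0_e=\psi^0(c_e/z)$. Then $\sum_ew^1_e=2s_ju_j/z$, so Lemma~\ref{lem:split} gives
\begin{equation}\label{eq:split}
N_j(w^0+w^1,4r_j)\le N_j(w^0,r_j)+32v_js_j/z .
\end{equation}
When the $T_i$ vanish, $w^0=0$ and $N_j(w^0,r_j)=0$, so that $\Gamma_j\le32s_j$. In that case $\beta$ fits at scale $j$ as soon as
\[
\nu_j:=\sum_e\min\big(|\Inct\beta|_e/u_j,1\big)\le s_j .
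\]

\emph{Proof of (i).} The numbers $\nu_j\le p$ are nondecreasing in $j$. Take all $T_i=0$, and let $s_j$ be the smallest power of two that is at least $\max(1,\nu_j)$. Then $\beta$ fits at all scales. If $s_j=1$, then $\Gamma_j\le32$. Otherwise $\nu_j>s_j/2$. A concave cost satisfies $\varphi(t)\ge\varphi(u_j)\min(t/u_j,1)$, hence $\varphi(u_j)\nu_j\le1$ and $\varphi(2\eta_j)\le\varphi(u_j)\le2/s_j$. Therefore
\[
\frac{\varphi(2\eta_j)}{\eta_j}\sum_ew_e^1\le\frac{4u_j}{z\eta_j}=\frac{64L}z .
\]
By Lemma~\ref{lem:bumps}, $N_j(w^1,4r_j)\le N_j(w^1,r_j)\le CLv_jH(\Theta_\varphi)/z$. In both cases $\Gamma_j\le CLH(\Theta_\varphi)$, and \eqref{eq:viaGamma} concludes.

\emph{Proof of (ii).} Let all the $s_j$ be equal to the smallest power of two that is at least $s+1$. We distinguish three cases.

If $\norm{\alpha}_\infty\ge2p$, then $K$ contains the $\ell_1$ ball of radius $2p$, by convexity and symmetry. So $\Theta_K\supset[-1,1]^n$ and $H(\Theta_K)\ge n$. The second bound of Lemma~\ref{lem:risk} concludes.

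If $\norm{\alpha}_\infty\le n^{-3}$, then $\norm{\alpha}_1\le1/n\le u_j$ and $\nu_j\le s+1$. With all $T_i=0$, the signal fits and $\Gamma_j\le64(s+1)$.

In the remaining case, let $T_i$ be the smallest power of two that is at least $\norm{\alpha}_{(k_i)}$. It lies in $[n^{-3},n^4]$ because $4p^2\le n^4$. Consider the cost
\[
\varphi(t)=\max_{0\le i\le\ell}\big(t/T_i-2^{-i}\big)_+ .
\]
The amplitudes of $\alpha$ of rank larger than $k_i$, if any, are at most $T_i2^{-i}$. Hence $\sum_e(|\alpha_e|/T_i-2^{-i})_+\le1$ for each $i$, and $\sum_e\varphi(|\alpha_e|)\le2L$. The vector
\[
c'_e=\frac{\varphi(|\alpha_e|)}{4L}+\frac{\one\{\theta_e\ne0\}}{2s_j}
\]
thus has mass at most one. It satisfies $\psi^0(c'_e)\ge|\alpha_e|$ for all $e$, and $\psi_j(c'_e)\ge u_j$ when $\theta_e\ne0$. So $\beta$ fits at all scales.

Since $\varphi(\psi^0(t))\le4Lt$, we have $\sum_e\varphi(w^0_e)\le4L/z$. Lemma~\ref{lem:bumps} and \eqref{eq:split} give
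\[
\Gamma_j\le32LH(\Theta_\varphi)+64(s+1).
\]
In view of \eqref{eq:basic} and \eqref{eq:viaGamma}, it remains to check that $\Theta_\varphi\subset8\Theta_K$. Let $\gamma\in\R^p$ satisfy $\sum_e\varphi(|\gamma_e|)\le1$. For $2^{i-1}<k\le k_i$,
\[
\norm{\gamma}_{(k)}\le T_i(k2^{-i}+1)\le2T_i\le4\norm{\alpha}_{(k_i)}\le8\norm{\alpha}_{(k)} .
\]
By summation by parts, $\langle f,\gamma/8\rangle\le\sum_k|f|_k^\downarrow|\alpha|_k^\downarrow$ for every $f\in\R^p$. The right-hand side is the support function of the convex hull of the signed permutations of $\alpha$. So $\gamma/8$ belongs to this hull, which is contained in $K$.
\end{proof}

\begin{cor}\label{cor:examples}
On every connected graph, the polynomial-time estimator of Theorem~\ref{thm:poly} satisfies
\[
\sup_{\xs\in\Theta}\EE\norm{\xe-\xs}^2\le CL^5R(\Theta)
\]
simultaneously for all the classes $\{\norm{\Inct\beta}_q\le B\}$ with $0\le q\le\infty$ and $B>0$, and for all the classes $\Theta_K$, in particular for all Graph-Slope balls. For the Mumford--Shah classes
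\[
\Theta=\Big\{\beta:\ \sum_e\min\big(|\Inct\beta|_e^2/B,\ 1/s\big)\le1\Big\},\qquad B>0,\ s\in[p],
\]
the same bound holds with $L^5+\bar d\,L^4$ in place of $L^5$, where $\bar d=2p/n$ is the average degree.
\end{cor}

\begin{proof}
Use \eqref{eq:basic} together with part (i) of the theorem for $q<1$, and with part (ii) and $s=0$ for convex classes. For a Mumford--Shah class, at most $s$ edges reach the cap $1/s$. So (ii) applies with $K=\{\norm{\alpha}^2\le B\}$, and $\Theta_K\subset\Theta$. The class also contains every signal with at most $s$ discontinuities. At least $n/2$ vertices have degree at most $2\bar d$. Spikes of height $\sigma$ on $\lfloor s/(2\bar d)\rfloor\le n/4$ of them, together with $H(\Theta)\ge\sigma^2$, give $H(\Theta)\ge\sigma^2s/(4\bar d)$.
\end{proof}

\begin{rem}
The polynomial degrees are large, the powers of $L$ have not been optimized, and we make no claim about practical performance. For specific classes and graphs, the specialized estimators of \cite{HR,BSV,FG} have smaller logarithmic factors. We do not know whether a dictionary satisfying \eqref{eq:oracle} for \emph{all} symmetric classes can be found in polynomial time. For costs that are neither convex nor concave, the opponent's problem resembles the length-bounded cut problem, which is hard to approximate under the Unique Games Conjecture \cite{Lee}.
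\end{rem}

\appendix

\section{Preliminary lemmas}

Throughout the appendix, $\sigma=1$. The first lemma bounds the risk in terms of the number of separated partners.

\begin{lem}\label{lem:risk}
For every dictionary $\Dict$, every chain $(P_1,\dots,P_J)\in\Dict$ and all $\beta,\xs\in\R^n$,
\[
\EE\norm{\xe_\Dict-\xs}^2\le C\Big[\norm{\beta-\xs}^2+\log(2+|\Dict|)+L^2+L^2\sum_{j=1}^J\frac{S_j(P_j,\beta)}{v_j}\Big].
\]
Moreover, $\EE\norm{\xe_\Dict-\xs}^2\le C[\,n+\log(2+|\Dict|)\,]$.
\end{lem}

\begin{proof}
\emph{Selection.} Condition on $y^+$ and fix a candidate $b$. Let $W$ be the maximum of $|\langle y^--\xs,b'-b\rangle|/\norm{b'-b}$ over the candidates $b'\ne b$, with $W=0$ if there is none. It is the maximum amplitude of at most $|\Dict|$ centered Gaussian variables of variance $2$, so $\EE W^2\le C\log(2+|\Dict|)$. By the definition of $\xe$,
\[
\norm{\xe-\xs}^2\le\norm{b-\xs}^2+2W\big(\norm{\xe-\xs}+\norm{b-\xs}\big),
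\]
whence $\norm{\xe-\xs}^2\le4\norm{b-\xs}^2+6W^2$. The choice $b=y^+$ proves the second claim. For the first one, we bound the risk of the output $b_J$ of the given chain.

\emph{Balancing.} By \eqref{eq:Q}, the rows of $Q_j$ sum to one. Each of the two terms in \eqref{eq:Q} has entries at most $1/v_j$ and column sums at most one. So $Q_j$ has entries at most $2/v_j$ and column sums at most $2$. If $|\beta(x)-\beta(x'')|>2u_j$, then for any $x'$ one of $\beta(x),\beta(x'')$ differs from $\beta(x')$ by more than $u_j$. This gives $\sep(Q_j,\beta,2u_j)\le2S_j(P_j,\beta)$. Since $2u_j=U_j/4$,
\[
\Sigma_j:=\sep(Q_j,\xs,U_j/2)\le2S_j(P_j,\beta)+3\,\big|\{x:|\xs(x)-\beta(x)|>U_j/8\}\big| .
\]
The $U_j=128L/\sqrt{v_j}$ decrease geometrically, so
\begin{equation}\label{eq:Sigma}
\sum_{j=1}^JU_j^2\Sigma_j\le C\norm{\beta-\xs}^2+CL^2\sum_{j=1}^J\frac{S_j(P_j,\beta)}{v_j}.
\end{equation}

\emph{One step of the filter.} Let $\zeta=y^+-\xs$, and for $0\le j\le J$ let
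\[
\Delta_j=b_j-\xs,\qquad\rho_j=(|\Delta_j|-U_j)_+ .
\]
Fix $j\ge1$ and write $U=U_{j-1}=8U_j$, $\Delta=\Delta_{j-1}$ and $\rho=\rho_{j-1}$. For a pair $(x,x')$, put $\delta=\xs(x')-\xs(x)$ and $f=\Delta(x')-\Delta(x)$. Then \eqref{eq:filter} reads
\[
g_j(x)+\Delta(x)=(Q_j\zeta)(x)+\sum_{x'}Q_j(x,x')\big[\clip_{3U}(\delta+f)-f\big].
\]
We have $|f|\le2U+\rho(x)+\rho(x')$. If $|\delta|\le U_j/2$, the bracket is at most
\[
|\delta|+(|\delta+f|-3U)_+\le U_j/2+\rho(x)+\rho(x')
\]
in absolute value. In all cases it is at most $5U+\rho(x)+\rho(x')$. Since $\clip_U$ is $1$-Lipschitz and $|\Delta(x)+\clip_U(-\Delta(x))|=\rho(x)$, we also have $|\Delta_j(x)|\le\rho(x)+|g_j(x)+\Delta(x)|$. Combining these bounds,
\[
\rho_j(x)\le2\rho(x)+(Q_j\rho)(x)+5U\sum_{x'}Q_j(x,x')\one\{|\delta|>U_j/2\}+\big(|(Q_j\zeta)(x)|-U_j/2\big)_+ .
\]
Let $Z_j$ be the sum over $x$ of the last term. We sum over $x$, use the bound on the column sums, and multiply by $U_j$:
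\[
U_j\norm{\rho_j}_1\le\tfrac12U_{j-1}\norm{\rho_{j-1}}_1+40U_j^2\Sigma_j+U_jZ_j .
\]
Summing over $j$ yields
\begin{equation}\label{eq:potential}
\sum_{j=0}^JU_j\norm{\rho_j}_1\le2U_0\norm{\rho_0}_1+80\sum_{j=1}^JU_j^2\Sigma_j+2\sum_{j=1}^JU_jZ_j .
\end{equation}

\emph{The final error.} The outer clipping ensures that $|b_J-b_j|\le\sum_{i\ge j}U_i\le2U_j$ at every vertex. Let $t=|\Delta_J(x)|$. If $4U_j<t\le4U_{j-1}$ for some $j\in[J]$, then $\rho_j(x)\ge t-3U_j\ge t/4$, so $t^2\le128U_j\rho_j(x)$. If $t>4U_0$, then $|\zeta(x)|>2U_0$ and $t\le2|\zeta(x)|$. Otherwise $t\le4U_J$. Hence
\[
\norm{\Delta_J}^2\le16nU_J^2+128\sum_{j=1}^JU_j\norm{\rho_j}_1+4\sum_x\zeta(x)^2\one\{|\zeta(x)|>2U_0\}.
\]
Here $nU_J^2\le CL^2$ because $v_J>n/64$. The variable $(Q_j\zeta)(x)$ is centered Gaussian with variance at most $4\eta_j^2$, while $U_j/2=64L\eta_j$. Likewise, $\zeta(x)$ has variance $2$ and $U_0=128L$. By the Gaussian tail bound, the expectations of $\sum_jU_jZ_j$, of $U_0\norm{\rho_0}_1$ and of the last sum above are at most $CnL^2e^{-L^2}\le C$. We conclude with \eqref{eq:Sigma} and \eqref{eq:potential}.
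\end{proof}

The next lemma turns isolated vertices into admissible bumps.

\begin{lem}\label{lem:bumps}
Let $j\in[J]$, let $w\in[0,\infty)^E$, and let $\varphi$ be a cost. Then
\[
N_j(w,r_j)\le8\max(1,A)\,v_j\,H(\Theta_\varphi),\qquad A=\min\Big\{\sum_e\varphi(w_e),\ \frac{\varphi(2\eta_j)}{\eta_j}\sum_ew_e\Big\}.
\]
\end{lem}

\begin{proof}
Drop the index $j$, and let $I$ be the set of the $N=N(w,r)$ vertices with $|B_w(x,r)|<v$.

\emph{Separated cores.} Start from $I'=I$. While $I'$ is not empty, pick $x\in I'$ and let $n_t=|I'\cap B_w(x,2t\eta)|$ for $t=0,\dots,L$. Since $r=2L\eta$, we have $1\le n_0\le n_L<v<2^L$. So $n_{t+1}\le2n_t$ for some $t<L$. Record the core $I'\cap B_w(x,2t\eta)$, and remove $B_w(x,2(t+1)\eta)$ from $I'$. The resulting cores $X_1,\dots,X_M$ are at mutual distance larger than $2\eta$, and $\sum_i|X_i|\ge N/2$.

Let $h_i=(\eta-d_w(\cdot,X_i))_+$. The supports of the $h_i$ are disjoint. Each lies in a ball $B_w(x,r)$ with $x\in I$, so it has fewer than $v$ vertices. For every edge $e=\{x,x'\}$,
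\begin{equation}\label{eq:lip}
\sum_i|h_i(x)-h_i(x')|\le w_e .
\end{equation}
This is the Lipschitz property of the distance if $e$ meets at most one support. If $x$ and $x'$ lie in the supports of $h_i$ and $h_k$ with $i\ne k$, the sum equals $2\eta-d_w(x,X_i)-d_w(x',X_k)\le d_w(x,x')$.

\emph{Bumps and their prices.} If the first term attains the minimum $A$, let $g_i=h_i$, and let $c_i$ be the sum of $\varphi(w_e)$ over the edges that meet the support of $h_i$. Otherwise, let $\partial_i(t)$ be the number of edges with exactly one endpoint in $\{h_i>t\}$. By \eqref{eq:lip}, $\int_0^\eta\sum_i\partial_i(t)\,dt\le\sum_ew_e$. So some $t\in(0,\eta)$ satisfies $\sum_i\partial_i(t)\le\sum_ew_e/\eta$, and we let $g_i=\eta\one\{h_i>t\}$ and $c_i=\varphi(2\eta)\partial_i(t)$.

In both cases the $g_i$ have disjoint supports, and
\[
\norm{g_i}^2\le v\eta^2=1,\qquad\sum_i\norm{g_i}^2\ge\frac N{2v},\qquad\sum_ic_i\le A':=2\max(1,A).
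\]
Moreover, every signed sum of a subfamily of total price $\sum c_i\le1$ belongs to $\Theta_\varphi$. This follows from \eqref{eq:lip} in the first case. In the second case it holds because all differences are at most $2\eta$.

\emph{Choosing a subfamily.} Order the bumps by decreasing ratio $\norm{g_i}^2/c_i$, and keep the longest initial segment of total price at most one. Its energy is at most $H(\Theta_\varphi)$. Either this segment is the whole family, or adding the next bump brings its price above one. In the latter case the extended segment carries at least a fraction $1/A'$ of the total energy, by the choice of the order. In both cases,
\[
\frac N{2vA'}\le H(\Theta_\varphi)+1\le2H(\Theta_\varphi).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:split}
For $w^0,w^1\in[0,\infty)^E$, $r>0$ and $j\in[J]$,
\[
N_j(w^0+w^1,4r)\le N_j(w^0,r)+\frac{2v_j}r\sum_ew_e^1 .
\]
\end{lem}

\begin{proof}
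Let $w=w^0+w^1$ and $I=\{x:|B_w(x,4r)|<v_j\}$. For $x\in I$, let $F_x$ be the set of edges with an endpoint in $B_w(x,2r)$.

Suppose that $\sum_{e\in F_x}w^1_e\le r$, and follow a simple path from $x$ of $w^0$-length at most $r$. By induction along the path, each of its edges lies in $F_x$ and each of its initial segments has $w$-length at most $2r$. Thus $B_{w^0}(x,r)\subset B_w(x,2r)$, and $x$ is counted by $N_j(w^0,r)$.

A given vertex lies in $B_w(x,2r)$ for fewer than $v_j$ vertices $x\in I$, since all such $x$ are within distance $4r$ of any one of them. Hence $\sum_{x\in I}\sum_{e\in F_x}w_e^1\le2v_j\sum_ew_e^1$. So at most $(2v_j/r)\sum_ew^1_e$ vertices of $I$ satisfy $\sum_{e\in F_x}w^1_e>r$.
\end{proof}

\end{document}
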